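\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbb P}\newcommand{\bE}{\mathbb E}
\newcommand{\cB}{\mathcal B}\newcommand{\cH}{\mathcal H}\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}\newcommand{\cW}{\mathcal W}\newcommand{\cA}{\mathcal A}
\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathsf v}\newcommand{\D}{\langle\partial\rangle}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}\newcommand{\tr}{\operatorname{tr}}
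\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title[Pesin's entropy formula without dissipation]{Pesin's Entropy Formula without Dissipation:\\ Random Dynamical Systems in a Banach Space and the Nonlinear Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves Ruelle's inequality and Pesin's entropy formula for a class of infinite dimensional random dynamical systems that are not quasi-compact: the derivative is an isometry up to a trace class operator. The entropy equals the exponential growth rate of the product of all singular values larger than one. An example shows that this rate cannot in general be replaced by the sum of the positive Lyapunov exponents. The results apply to the defocusing nonlinear wave equation on the circle with its Gibbs measure, whose Kolmogorov--Sinai entropy is shown to be finite and given by the formula.
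\end{abstract}

\keywords{entropy formula, volume growth, random dynamical systems, Hamiltonian PDE, Gibbs measure}
\subjclass[2020]{37A35, 37H15, 37K55, 37L55, 35L71}
\maketitle

\section{Introduction and setting}\label{S1}

\subsection{Introduction}
Pesin's entropy formula \cite{Pesin} began as a theorem about conservative systems. If a smooth map of a compact manifold preserves an absolutely continuous measure, such as the Liouville measure of a Hamiltonian flow, then its entropy equals the rate at which the derivative expands volumes. In finite dimensions this rate is the sum of the positive Lyapunov exponents. For other invariant measures it is an upper bound \cite{Ruelle78}, attained exactly by the SRB measures \cite{LY85}. Random versions of these results can be found in \cite{LY88,BL,Biskamp}.

A long line of work has carried the theory to infinite dimensions, with partial differential equations in view. It rests on the multiplicative ergodic theorems of Ruelle \cite{Ruelle82}, Thieullen \cite{Thieullen}, and Lian and Lu \cite{LL}. Ruelle's inequality in Banach spaces is proved in \cite{Thieullen,LS14}. The entropy formula and the characterization of SRB measures are due to Li and Shu \cite{LS13} in Hilbert spaces, to Blumenthal and Young \cite{BY} in Banach spaces, and to Luo and Zhao \cite{LZ} for random systems in Banach spaces.

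All these entropy theorems assume that the derivative cocycle contracts all but finitely many directions; this is hypothesis (H3) in \cite{BY,LZ}. A Hamiltonian equation such as
\[
u_{tt}-u_{yy}+u+u^3=0,\qquad y\in\T=\R/2\pi\Z,
\]
does not have this property, because its high frequencies rotate instead of decaying. Yet this equation, with its invariant Gibbs measure \cite{Friedlander,MV,Zhidkov}, is the direct analogue of the systems for which Pesin's formula was first proved. To our knowledge it was not known whether its entropy is finite, or how it is related to the linearized flow.

This paper answers both questions. We consider random dynamical systems whose derivative is orthogonal up to a suitable trace class operator, and prove that
\begin{equation}\label{eq:intro}
h(\mu|\bP)=\lim_{n\to\infty}\frac1n\int\sum_{i\ge1}\log^+s_i(Df^n_\om(x))\,d\mu<\infty
\end{equation}
when $\mu$ is absolutely continuous with respect to a product measure. Here the $s_i$ are the singular values. The inequality $\le$ does not need absolute continuity. Interchanging the sum and the limit in \eqref{eq:intro} would give the classical statement, but that statement is false in this class: we give an example with positive entropy in which every Lyapunov exponent is zero.

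The usual proofs break down for two reasons. The covering argument of \cite{Ruelle78} loses a constant for each direction that is not contracted, and there are infinitely many such directions. The lower bounds use either a gap in the Lyapunov spectrum \cite{Pesin,Mane}, or Yomdin's theory for discs of a fixed dimension \cite{Kozlovski,Burguet}. In our example neither would detect any entropy.

For the upper bound we follow the orbit with a noisy finite dimensional estimate whose error is exactly Gaussian, and compute the information needed to maintain it. The linear step is borrowed from sequential rate distortion theory \cite{TSM}. For the lower bound we show that the volume growth is realized by a Jacobian minor in $o(n)$ coordinates, and then apply the area formula. The main point is to bound the multiplicity in that formula. We use the Bezoutian, the determinant of a secant operator, which classically vanishes at pairs of distinct solutions of a system of equations \cite{BCRS}. Along an orbit it turns out to have small approximate rank, so the solutions are few.

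Some questions are left open. We do not prove that the entropy of the wave equation is positive, nor decide whether the sum and the limit in \eqref{eq:intro} commute for that equation. The nonlinear Schr\"odinger equation lacks the smoothing that we use and is not covered.

The rest of this section states the results. Section \ref{S2} collects facts about information and exterior powers, and Section \ref{S3} studies the volume growth. The two abstract theorems are proved in Section \ref{S4}. Section \ref{S5} treats the wave equation, and Section \ref{S6} contains the example.

\subsection{Settings and statements of the main results}
Let $\cH=\bigoplus_{l\ge1}\cH_l$ be a real Hilbert space with norm $|\cdot|$, where the sum is orthogonal and $1\le\dim\cH_l\le C2^l$. Let $W$ be the operator equal to $2^l$ on $\cH_l$, and fix an orthonormal basis $(e_j)$ with $We_j=w_je_j$. For $N=1,2,4,\dots$ let $P_N$ be the projection onto the span of the $e_j$ with $w_j\le N$. It has rank at most $CN$, and $P_1=0$. We write $\cH^{1/2}$ for the domain of $W^{1/2}$, with norm $|W^{1/2}\cdot|$.

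The phase space is a separable Banach space $(\cB,\|\cdot\|)$ that contains $\cH$ continuously and densely. We assume that the coordinates $x\mapsto\langle x,e_j\rangle$ extend to functionals on $\cB$ of norm at most $w_j^C$ and separate its points. In particular, $P_N$ is defined on $\cB$.

Let $\theta$ be an invertible measure preserving transformation of a standard probability space $(\Om,\bP)$. Let $\Phi(\om,x)=(\theta\om,f_\om(x))$ be a measurable map of $\Om\times\cB$, and let $\mu$ be a $\Phi$-invariant probability measure with marginal $\bP$. We write $z=(\om,x)$ and $f^n_\om=f_{\theta^{n-1}\om}\circ\dots\circ f_\om$. Deterministic systems correspond to a one-point space $\Om$. A function is called \emph{tame} if it belongs to $L^m(\mu)$ for every $m<\infty$.

\medskip
\noindent\textbf{Basic assumptions.} There is a tame function $L\ge1$ such that the following hold.
\begin{enumerate}
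\item[(H1)] There is a bounded operator $S$ on $\cB$, mapping each $\cH_l$ orthogonally onto itself, with the following property. For $\mu$-a.e.\ $z$, the map $g_\om=f_\om-S$ is $C^2$ from the ball of radius $1/L(z)$ about $x$ in $\cB$ into $\cH^{1/2}$, and its first two derivatives are bounded there by $L(z)$.
\item[(H2)] There is $\eps>0$ such that $Df_\om(x)|_\cH=U(z)+K(z)$ almost everywhere, where $U$ and $K$ have measurable matrix entries, $U$ maps each $\cH_l$ orthogonally onto itself, and
\[
\|W^{1/2+2\eps}K(z)W^{2\eps}\|_2\le L(z).
\]
Here $\|\cdot\|_2$ is the Hilbert--Schmidt norm.
\item[(H3)] There are $a>2b\ge0$ such that, for all $m$ and $N$,
\[
\Big(\int\|x-P_Nx\|^m d\mu\Big)^{1/m}\le C_mN^{-a},\qquad (\bE\|\xi\|^m)^{1/m}\le C_mN^b,
\]
where $\xi$ is a standard Gaussian vector in $P_N\cH$.
\end{enumerate}

Condition (H1) says that the nonlinear part of the map is smoothing. Condition (H2) takes the place of quasi-compactness. Under it the measure of noncompactness of $Df^n_\om(x)|_\cH$ has exponential growth rate zero.

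For a bounded operator $A$ on a Hilbert space let $s_i(A)=\inf\{\|A-R\|:\rank R<i\}$, and put
\[
\vol(A)=\log\sup_{m\ge0}\|\Lambda^mA\|=\sum_{i\ge1}\log^+s_i(A).
\]
Thus $e^{\vol(A)}$ is the largest factor by which $A$ expands a finite dimensional volume. From now on derivatives are regarded as operators on $\cH$. Under (H2) the sequence $\vol(Df^n_\om(x))$ is subadditive and integrable (see Section \ref{S2}). So the \emph{volume growth rate}
\[
\chi(z)=\lim_{n\to\infty}\frac1n\vol(Df^n_\om(x))
\]
exists almost everywhere and in $L^1(\mu)$. The Lyapunov exponents are defined by $\lambda_1+\dots+\lambda_m=\lim\frac1n\log\|\Lambda^mDf_\om^n(x)\|$, and they satisfy
\begin{equation}\label{eq:exps}
\sum_{i\ge1}\lambda_i^+(z)\le\chi(z).
\end{equation}
Let $h(\mu|\bP)$ be the entropy of $(\Phi,\mu)$ conditioned on the base.

\begin{maintheorem}\label{ThmA}
If $(\Phi,\mu)$ satisfies (H1)--(H3), then $h(\mu|\bP)\le\int\chi\,d\mu<\infty$.
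\end{maintheorem}

\noindent\textbf{Two further conditions.}
\begin{enumerate}
\item[(H4)] There is $p\in(0,1)$ such that for each $\delta>0$ some set of full measure has a countable measurable partition $\cP$ of finite entropy with the following property. On each $\om$-section $P$ of an atom there are functions $\varphi_\alpha:P\to[-1,1]$ and $C_\alpha:P\to\{\text{trace class operators on }\cH\}$, indexed by a countable set, with
\[
\sum_\alpha\sup_{x\in P}\|C_\alpha(x)\|_1^p\le\delta .
\]
The operator $R(x,x')=\sum_\alpha\varphi_\alpha(x')C_\alpha(x)$ vanishes for $x'=x$, and
\[
f_\om(x)-f_\om(x')=\big(Df_\om(x)+R(x,x')\big)(x-x')\quad\text{if }x,x'\in P,\ x-x'\in\cH .
\]
\item[(H5)] We have $\mu\ll\bP\otimes\rho$, where $\rho$ is a probability measure on $\cB$ under which the coordinates $\langle x,e_j\rangle$ are independent and have densities bounded by $w_j^C$.
\end{enumerate}

Condition (H4) is a smoothness assumption. For a $C^\infty$ map of finitely many variables it follows by expanding in Fourier series on small cubes, as in Section \ref{S6}. Condition (H5) is the substitute for absolute continuity with respect to Lebesgue measure.

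\begin{maintheorem}\label{ThmB}
If $(\Phi,\mu)$ satisfies (H1)--(H5), then
\[
h(\mu|\bP)=\int\chi\,d\mu .
\]
Moreover, there is a system satisfying (H1)--(H5) with $h(\mu|\bP)>0$ all of whose Lyapunov exponents vanish.
\end{maintheorem}

Now let $F$ be an even polynomial of degree $d\ge4$ with nonnegative coefficients, and consider
\begin{equation}\label{eq:NLW}
u_{tt}-u_{yy}+u+F'(u)=0,\qquad y\in\T .
\end{equation}
For $\beta>0$ let $\rho$ be the Gaussian measure on pairs $(u,u_t)$ with formal density $\exp(-\frac\beta2\int(u_t^2+u_y^2+u^2)\,dy)$. The Gibbs measure is $d\mu=Z^{-1}\exp(-\beta\int F(u)\,dy)\,d\rho$. It is known that $\mu$-almost every initial datum gives a global solution with $u$ continuous, and that the flow preserves $\mu$; see \cite{MV}, and also \cite{Friedlander,Zhidkov}. Let $f$ be the time-one map.

\begin{maintheorem}\label{ThmC}
For every such $F$ and every $\beta>0$,
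\[
h_\mu(f)=\lim_{n\to\infty}\frac1n\int\sum_{i\ge1}\log^+s_i(Df^n)\,d\mu<\infty,
\]
where the singular values are taken in $H^{1/2}\times H^{-1/2}$. In particular $\int\sum_i\lambda_i^+d\mu\le h_\mu(f)$. If $h_N$ is the Gibbs average of the sum of the positive Lyapunov exponents of the Galerkin truncation of \eqref{eq:NLW} to the frequencies $|k|<N-1$, where $N=2,4,8,\dots$, then
\[
\limsup_{N\to\infty}h_N\le h_\mu(f).
\]
\end{maintheorem}

So the entropy of the wave equation is positive as soon as it has a positive exponent on a set of positive measure, or the numbers $h_N$ do not tend to zero.

\medskip
\noindent\textbf{Guide to notation.}
\begin{itemize}
\item For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_p$ is the Schatten (quasi-)norm. Operators on $\cH$ are complexified when needed.
\item $\Gamma(A)=\bigoplus_{m\ge0}\Lambda^mA$ acts on $\bigoplus_{m\ge0}\Lambda^m\cH$. This space has the orthonormal basis $e_I=\bigwedge_{j\in I}e_j$, where $I$ runs over the finite sets of indices.
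\item $\det_{IJ}A=\langle\Gamma(A)e_J,e_I\rangle$ is the minor with rows $I$ and columns $J$. The empty minor is $1$.
\item $\cE(I)=\sum_{j\in I}\log w_j$ is the weight of $I$.
\item $\cP^n=\bigvee_{i=0}^{n-1}\Phi^{-i}\cP$, and $\mu_\om$ are the conditional measures of $\mu$ on the fibres.
\end{itemize}

\section{Preliminaries}\label{S2}

\subsection{Conditional entropy and information}
By definition, $h(\mu|\bP)$ is the supremum of $\lim\frac1nH(\cP^n|\om)$ over finite measurable partitions $\cP$ of $\Om\times\cB$. Countable partitions of finite entropy give the same supremum. Replacing $\Phi$ by $\Phi^T$ multiplies it by $T$.

We use the chain rule for mutual information and the standard bound
\begin{equation}\label{eq:KL}
I(X;Y|Z)\le\bE\,\mathrm{KL}\big(\mathrm{law}(Y|X,Z)\,\big\|\,q(Z,\cdot)\big),
\end{equation}
which holds for every probability kernel $q$; see \cite{Gray}.

\begin{lemma}\label{Lem:Fano}
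Let $\cP$ be a finite partition, let $(\om,x)$ have law $\mu$, and let $Y^{(N)}$ be random vectors with $\|Y^{(N)}-x\|\to0$ in probability. Then $H(\cP|\om,Y^{(N)})\to0$.
\end{lemma}

\begin{proof}
Approximate $\cP$ in measure by a partition whose atoms are finite unions of sets $\Om'\times B'$, where $\mu(\Om\times\partial B')=0$. The points $(\om,Y^{(N)})$ and $(\om,x)$ lie in the same atom of the new partition with probability tending to one. Fano's inequality gives the claim.
\end{proof}

\subsection{Volumes and exterior powers}

\begin{lemma}\label{Lem:vol}
Let $A,A'$ be bounded operators, let $U$ be unitary, and let $R,K$ be of trace class.
\begin{enumerate}
\item[(a)] $\vol(AA')\le\vol(A)+\vol(A')$, $\vol(U)=0$, and $\vol(AA^*)=2\vol(A)$.
\item[(b)] If $R$ has rank one, then $t\mapsto\Lambda^m(A+tR)$ is affine for every $m$.
\item[(c)] $\vol(A+R)\le\vol(A)+\log\det(1+|R|)\le\vol(A)+\|R\|_1$.
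\item[(d)] $e^{\vol(U+K)}\le\|\Gamma(K)\|_1=\det(1+|K|)\le3^{\rank K}e^{\vol(U+K)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. If $R=\langle\cdot,\zeta\rangle\xi$, then $\Lambda^m(A+tR)-\Lambda^mA=t\,\xi\wedge(\Lambda^{m-1}A)\iota_\zeta$, where $\iota_\zeta$ is the interior product. This proves (b), and shows that $e^{\vol(A+R)}\le(1+\|R\|)e^{\vol(A)}$. Adding the terms of the singular value decomposition of a general $R$ one at a time gives (c).

The singular values of $\Gamma(K)$ are the products $\prod_{i\in I}s_i(K)$, which gives the equality in (d). The first inequality is (c). The second follows from $1+s_i(K)\le2+s_i(U+K)$.
\end{proof}

Let $\Pi_l$ be the projection onto $\cH_l$. Since $\dim\cH_l\le C2^l$, (H2) implies
\begin{equation}\label{eq:block}
\|\Pi_lK(z)\Pi_{l'}\|_1\le CL(z)2^{-2\eps(l+l')}.
\end{equation}
In particular $\vol(Df_\om(x))\le\|K(z)\|_1\le CL(z)$.

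Polynomials in $L,L\circ\Phi,\dots,L\circ\Phi^{T-1}$ are tame, and $S$ and $U$ commute with $W$. Hence (H1)--(H3) hold for every power $\Phi^T$. By the Borel--Cantelli lemma, $\max_{i<n}L(\Phi^iz)=n^{o(1)}$ almost everywhere, and the same is true of any tame function $\ge1$.

Finally, there are few sets of small weight, and they are small:
\begin{equation}\label{eq:count}
\#\{I:\cE(I)\le E\}\le e^{2E}\prod_j(1+w_j^{-2})\le Ce^{2E},\qquad |I|\le CN+\frac{\cE(I)}{\log N}
\end{equation}
for every $N\ge2$. In particular, $\cE(I)=O(n)$ implies $|I|=o(n)$.

\section{Volume growth}\label{S3}

In this section we assume (H1) and (H2). We write $A_i=U_i+K_i$ for the derivative at $\Phi^iz$. Products are ordered so that $\prod_{i<n}A_i=Df^n_\om(x)$.

\subsection{Perturbations of the cocycle}

\begin{lemma}\label{Lem:stable}
For every $\eta>0$ there are a constant $M_0$, a set $G$ with $\mu(G)>1-\eta$, and measurable functions $L_i\ge1$ with the following properties. For $z\in G$ we have $\max_{i<n}L_i=n^{o(1)}$. For $z\in G$ and $n$ larger than a measurable function of $z$, we have $\sum_{i<n}L_i\le M_0n$ and
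\begin{equation}\label{eq:stable}
\vol\Big(\prod_{i<n}(A_i+R_i)\Big)\le n(\chi(z)+\eta)+\sum_{i<n}L_i\|R_i\|_1
\end{equation}
for all complex trace class operators $R_0,\dots,R_{n-1}$.
\end{lemma}

\begin{proof}
Divide time into blocks of length $T$. Put $a_i=1+\|K_i\|_1$, which bounds both $\|A_i\|$ and $\vol(A_i)$. Let $L_i$ be the product of $1+a_j$ over the block containing $i$. We claim that on a block, or on an initial part of one,
\[
\vol\Big(\prod(A_i+R_i)\Big)\le\vol\Big(\prod A_i\Big)+\sum L_i\|R_i\|_1 .
\]
If all $\|R_i\|_1\le1$, the two products differ by at most $\sum L_i\|R_i\|_1$ in trace norm, and Lemma \ref{Lem:vol}(c) applies. Otherwise $\sum\|R_i\|_1\ge1$, and the left side is at most $\sum(a_i+\|R_i\|_1)\le(1+\sum a_i)\sum\|R_i\|_1$. This proves the claim.

Now sum over the blocks. The unperturbed product over the last, incomplete block contributes $o(n)$. By Birkhoff's theorem for $\Phi^T$, the other unperturbed products contribute $n\chi_T(z)+o(n)$, where $\chi_T\ge\chi$ and
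\[
\int\chi_T\,d\mu=\frac1T\int\vol(Df^T_\om(x))\,d\mu\longrightarrow\int\chi\,d\mu\qquad(T\to\infty).
\]
For large $T$ we therefore have $\chi_T<\chi+\eta$ outside a set of measure less than $\eta/2$. The function $L_0$ is tame, so the assertions on the $L_i$ hold after removing another set of measure less than $\eta/2$.
\end{proof}

\subsection{Localization of the volume growth}
The subspaces that realize $\chi$ at time $n$ may have unbounded dimension. The next proposition shows that they can be chosen among few coordinate subspaces.

\begin{proposition}\label{Prop:minor}
There is a constant $C_0$ with the following property. For every $\eta>0$, almost every $z$ and all large $n$, there are sets $I,J$ with $|I|=|J|$ such that
\[
\cE(I),\,\cE(J)\le C_0\eta n,\qquad|\textstyle\det_{IJ}Df^n_\om(x)|\ge e^{n(\chi(z)-C_0\eta)}.
\]
Consequently $\chi(z)=\lim\frac1n\log\sup_{I,J}|\det_{IJ}Df_\om^n(x)|$ almost everywhere.
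\end{proposition}

\begin{proof}
Applying Lemma \ref{Lem:stable} with parameters $\eta'\le\eta$ that tend to zero, we may assume that its conclusion holds at $z$. Put $U^{(n)}=\prod_{i<n}U_i$ and $K^{(n)}=Df^n_\om(x)-U^{(n)}$. The main step is to prove that, for large $n$,
\begin{equation}\label{eq:weighted}
\|\Gamma(W^\eps K^{(n)}W^\eps)\|_1\le e^{n(\chi+2\eta)} .
\end{equation}

\emph{Step 1: expansion in rank one terms.} Let $N$ be a power of two with $\sqrt n\le N<2\sqrt n$. Take $n$ so large that $L(\Phi^iz)$ and $L_i$ are at most $n^{\eps/8}$ for $i<n$. Apply the singular value decomposition to each block $\Pi_lK_i\Pi_{l'}$ with $\max(2^l,2^{l'})>N$. This gives
\[
K_i=P_NK_iP_N+\sum_{\alpha\in\cA_i}c_\alpha\langle\cdot,\zeta_\alpha\rangle\xi_\alpha ,
\]
where the index sets $\cA_i$ are disjoint, $c_\alpha\ge0$, and $\xi_\alpha\in\cH_{l_\alpha}$ and $\zeta_\alpha\in\cH_{l'_\alpha}$ are unit vectors. Put $\varpi_\alpha=2^{\eps(l_\alpha+l'_\alpha)}$. By \eqref{eq:block},
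\begin{equation}\label{eq:tail}
\sum_{\alpha\in\cA_i}c_\alpha\varpi_\alpha\le Cn^{\eps/8}N^{-\eps}\le Cn^{-3\eps/8}.
\end{equation}

Replace the $c_\alpha$ by variables $t_\alpha$, of which only finitely many are nonzero. Denote the resulting operators by $K_i(t)$ and $K^{(n)}(t)=\prod(U_i+K_i(t))-U^{(n)}$, and let
\[
\Theta(t)=\Gamma(W^\eps K^{(n)}(t)W^\eps).
\]
The operator $K^{(n)}(t)$ is affine in each $t_\alpha$, with slope of rank at most one. By Lemma \ref{Lem:vol}(b), $\Theta$ is affine in each $t_\alpha$ too. With $\tau=n^{-\eps/8}$ we therefore have
\begin{equation}\label{eq:multi}
\Theta(t)=\sum_{\mathcal S\text{ finite}}\Theta_{\mathcal S}\prod_{\alpha\in\mathcal S}t_\alpha,\qquad
\Theta_{\mathcal S}=\tau^{-|\mathcal S|}\sum_{\mathcal S'\subset\mathcal S}(-1)^{|\mathcal S\setminus\mathcal S'|}\Theta(\tau\mathbf 1_{\mathcal S'}).
\end{equation}

\emph{Step 2: the coefficients.} Let $t=\tau\mathbf 1_{\mathcal S}$ and $m=|\mathcal S|$. By \eqref{eq:stable} and \eqref{eq:tail},
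\[
\vol(U^{(n)}+K^{(n)}(t))\le n(\chi+\eta)+Cn^{1-\eps/4}+m .
\]
Next we use the identity
\[
K^{(n)}(t)=\sum_{i<n}U_{n-1}\cdots U_{i+1}K_i(t)\prod_{j<i}(U_j+K_j(t)).
\]
It shows that the range of $K^{(n)}(t)$ lies in the span of $P_N\cH$ and of one vector in $\cH_{l_\alpha}$ for each $\alpha\in\mathcal S$. This span is $W$-invariant and has dimension at most $CN+m$. The norm of $\Gamma(W^\eps)$ on its exterior algebra is the product of the eigenvalues of $W^\eps$ on it, which is at most $N^{\eps CN}\prod_{\mathcal S}2^{\eps l_\alpha}$. The same statements hold for the adjoint of $K^{(n)}(t)$, with $l'_\alpha$ in place of $l_\alpha$.

Lemma \ref{Lem:vol}(d) and $N\log N=o(n)$ now give
\[
\|\Theta(\tau\mathbf 1_{\mathcal S})\|_1\le e^{n(\chi+\eta)+o(n)}\prod_{\alpha\in\mathcal S}(3e\,\varpi_\alpha),
\]
uniformly in $\mathcal S$. Insert this bound in \eqref{eq:multi}. If $0\le t_\alpha\le c_\alpha$ for all $\alpha$, then \eqref{eq:tail} gives
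\[
\|\Theta(t)\|_1\le e^{n(\chi+\eta)+o(n)}\prod_\alpha\Big(1+\frac{6e\,c_\alpha\varpi_\alpha}{\tau}\Big)\le e^{n(\chi+\eta)+o(n)}.
\]
As $t$ increases to $(c_\alpha)$, the operators $W^\eps K^{(n)}(t)W^\eps$ converge in trace norm to $W^\eps K^{(n)}W^\eps$. This proves \eqref{eq:weighted}.

\emph{Step 3: choice of a minor.} By Lemma \ref{Lem:vol}(d), $\|\Gamma(K^{(n)})\|_1\ge e^{n(\chi-\eta)}$ for large $n$. Let $Q$ be the projection onto the span of the $e_I$ with $\cE(I)\le4\eta n/\eps$. Since $\Gamma(W^{-\eps})e_I=e^{-\eps\cE(I)}e_I$, the bound \eqref{eq:weighted} shows that $(1-Q)\Gamma(K^{(n)})$ and $\Gamma(K^{(n)})(1-Q)$ have trace norm at most $e^{n(\chi-2\eta)}$. Hence
\[
\sum_{\cE(I),\,\cE(J)\le4\eta n/\eps}|\textstyle\det_{IJ}K^{(n)}|\ \ge\ \|Q\Gamma(K^{(n)})Q\|_1\ \ge\ \frac12e^{n(\chi-\eta)} .
\]
By \eqref{eq:count}, one of these minors is at least $e^{n(\chi-C\eta)}$, with $C$ depending only on $\eps$.

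Finally, Laplace's expansion writes $\det_{IJ}(Df^n_\om(x)-U^{(n)})$ as a sum of at most $4^{|I|}=e^{o(n)}$ terms. Each is, up to sign, a minor $\det_{I'J'}Df^n_\om(x)$ with $I'\subset I$ and $J'\subset J$, multiplied by a minor of $U^{(n)}$. Minors of $U^{(n)}$ have modulus at most one, so one of the pairs $I',J'$ is as required.
\end{proof}

\section{Proof of the main theorems}\label{S4}

\subsection{Volume growth bounds the entropy}

\begin{proof}[Proof of Theorem \ref{ThmA}]
It suffices to prove
\begin{equation}\label{eq:onestep}
h(\mu|\bP)\le\int\vol(Df_\om(x))\,d\mu ,
\end{equation}
because we can then apply this to $\Phi^T$, divide by $T$ and let $T\to\infty$.

Fix a finite partition $\cP$ and $\tau\in(0,1)$. By (H2) we can write
\[
Df_\om(x)=(1+KU^*)U=\big(B(z)+E(z)\big)U(z),\qquad\int\|W^{1/2+2\eps}E\|_2^2\,d\mu\le\tau^2 ,
\]
where $B$ takes finitely many values and $B-1=P_M(B-1)P_M$ for some $M$. Since $W^{-1/2-2\eps}$ is Hilbert--Schmidt, Lemma \ref{Lem:vol}(c) gives
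\begin{equation}\label{eq:B}
\int\vol(B)\,d\mu\le\int\vol(Df_\om(x))\,d\mu+C\tau .
\end{equation}
For $N\ge\max(M,2)$ put
\[
\delta=N^{-a/2-b},\qquad\kappa=\tau W^{-1-4\eps}+(\log N)^{-2}W^{-1}\quad\text{on }P_N\cH .
\]
Then $\tr\kappa\le C\tau+o(1)$. Here and below $o(1)$ refers to $N\to\infty$, with $\cP$, $\tau$ and $B$ fixed.

\emph{Step 1: the estimates.} Let $z$ have law $\mu$, and write $x_i=f^i_\om(x)$, $B_i=B(\Phi^iz)$ and $U_i=U(\Phi^iz)$. Let $\xi_0$ and $\xi_i',\xi_i''$ $(i\ge0)$ be standard Gaussian vectors in $P_N\cH$, independent of each other and of $z$. Given $\xi_i$, put
\[
\zeta_i=B_iU_i\xi_i+\kappa^{1/2}\xi'_i,\qquad\Sigma_i=B_iB_i^*+\kappa\quad\text{on }P_N\cH .
\]
Choose an orthonormal eigenbasis of $\Sigma_i$ as a function of $B_i$. We define $\xi_{i+1}$ coordinatewise in this basis: a coordinate with eigenvalue $c$ is the corresponding coordinate of
\begin{equation}\label{eq:update}
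\zeta_i+\sqrt{1-c}\;\xi_i''\quad\text{if }c\le1,\qquad\quad c^{-1}\zeta_i+\sqrt{1-c^{-1}}\;\xi_i''\quad\text{if }c>1 .
\end{equation}
By induction, conditionally on $z$ the vector $\zeta_i$ is centred Gaussian with covariance $\Sigma_i$, and $\xi_{i+1}$ is standard Gaussian. Define
\[
Y_i=P_Nx_i+\delta\xi_i,\qquad Y_i'=P_Nx_{i+1}+\delta\zeta_i .
\]
The law of $(\Phi^iz,Y_i)$ does not depend on $i$. By (H3), $\|Y_0-x\|$ is $O(N^{-a/2})$ in every $L^m$.

\emph{Step 2: their information content.} We reveal $Y_0,B_0,Y_0',Y_1,B_1,\dots,Y_n$ in this order. For each term we bound the information that it gives about $x$, conditionally on $\om$ and on the earlier terms. Note that $z$ and the earlier terms determine the $\xi_i$ and $\zeta_i$ used so far.

By \eqref{eq:KL}, the term $Y_0$ gives at most $\frac12\delta^{-2}\int|P_Nx|^2d\mu<\infty$. The term $B_i$ gives at most $H(B_0|\om,Y_0)$, which is $o(1)$ by Lemma \ref{Lem:Fano}.

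Consider $Y_i'$. Let $\pi_\om(y)=P_Nf_\om(y)$ if $\|f_\om(y)\|\le N$, and $\pi_\om(y)=0$ otherwise. Apply \eqref{eq:KL} with the Gaussian kernel of mean $\pi_{\theta^i\om}(Y_i)$ and covariance $\delta^2\kappa$. This bounds the information by
\[
\tfrac12\delta^{-2}\,\bE|\kappa^{-1/2}r|^2,\qquad r=\pi_\om(Y_0)-P_Nf_\om(x)-\delta BU\xi_0 .
\]
The event that $\|Y_0-x\|\ge1/L(z)$ or $\|f_\om(Y_0)\|>N$ has probability $O(N^{-m})$ for every $m$. The fourth moment of $\delta^{-1}|\kappa^{-1/2}r|$ is bounded by a fixed power of $N$. So this event contributes $o(1)$.

Outside this event, since $S$ commutes with $P_N$,
\[
r=\delta P_NEU\xi_0+P_Nr',\qquad r'=g_\om(Y_0)-g_\om(x)-\delta Dg_\om(x)\xi_0 .
\]
By (H1), $|W^{1/2}r'|\le L(z)(\|x-P_Nx\|+\|Y_0-x\|^2)$, which is $O(N^{-a})$ in $L^2$. We use $\kappa^{-1}\le\tau^{-1}W^{1+4\eps}$ for the first part of $r$ and $\kappa^{-1}\le(\log N)^2W$ for the second. The information given by $Y_i'$ is then at most
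\[
\tau+O\big((\log N)^2N^{2b-a}\big)+o(1)=\tau+o(1).
\]

Consider finally $Y_{i+1}=Y_i'+\delta(\xi_{i+1}-\zeta_i)$. In \eqref{eq:KL} use the kernel under which the coordinates of $\xi_{i+1}-\zeta_i$ in the eigenbasis are independent with laws $\mathcal N(0,|c-1|)$. By \eqref{eq:update}, this is the true conditional law when $c\le1$. When $c>1$, the true conditional law is $\mathcal N(-(1-c^{-1})\zeta,\,1-c^{-1})$, where the coordinate $\zeta$ of $\zeta_i$ has variance $c$. The mean relative entropy in this coordinate is
\[
\frac12\Big[\frac{(1-c^{-1})+(1-c^{-1})^2c}{c-1}-1+\log c\Big]=\frac12\log c .
\]
So, by Lemma \ref{Lem:vol}, the information given by $Y_{i+1}$ is at most
\[
\tfrac12\bE\,\vol(\Sigma_i)\le\int\vol(B)\,d\mu+\tfrac12\tr\kappa .
\]

\emph{Step 3: conclusion.} We have
\[
H(\cP^n|\om)\le I(x;Y_0,B_0,Y_0',\dots,Y_n\,|\,\om)+nH(\cP|\om,Y_0).
\]
Divide by $n$ and let $n\to\infty$. The chain rule, Step 2, Lemma \ref{Lem:Fano} and \eqref{eq:B} give
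\[
\lim_{n\to\infty}\frac1nH(\cP^n|\om)\le\int\vol(Df_\om(x))\,d\mu+C\tau+o(1).
\]
Letting $N\to\infty$ and then $\tau\to0$ proves \eqref{eq:onestep}.
\end{proof}

\subsection{Absolute continuity implies the entropy formula}
We first bound the number of solutions of a finite system of equations in an atom of $\cP^n$.

\begin{lemma}\label{Lem:Bezout}
Let $\delta_0,\delta,\eta>0$ satisfy $(e/\delta_0)^p\delta\le1-e^{-\eta}$, and let $\cP$ be the partition that (H4) provides for $\delta$. Fix $\om$, $n$, and sets $I,J$ with $|I|=|J|$. Let $X$ be a finite subset of the $\om$-section of an atom of $\cP^n$. Assume that
\begin{enumerate}
\item[(i)] all differences of points of $X$ lie in $\operatorname{span}\{e_j:j\in J\}$;
\item[(ii)] the coordinates of $f^n_\om(x)$ with indices in $I$ are the same for all $x\in X$;
\item[(iii)] there are $m_0,m_1>0$ such that, for every $x\in X$, we have $|\det_{IJ}Df^n_\om(x)|\ge m_0$ and
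\[
\Big|\textstyle\det_{IJ}\prod_{i<n}\big(Df_{\theta^i\om}(f^i_\om x)+R_i\big)\Big|\le m_1
\]
for all complex $R_i$ with $\|R_i\|_1\le\delta_0$.
\end{enumerate}
Then $|X|^{1-p}\le(m_1/m_0)^pe^{\eta n}$.
\end{lemma}

\begin{proof}
For $x\in X$ let $\Delta_x(R_0,\dots,R_{n-1})$ be the determinant in (iii). For $x,x'\in X$ define the Bezoutian $\Delta(x,x')$ by substituting for $R_i$ the operator $R(f^i_\om x,f^i_\om x')$ of (H4).

The resulting product of operators maps $x-x'$ to $f^n_\om(x)-f^n_\om(x')$. By (i) and (ii), its $(I,J)$ submatrix annihilates $x-x'$. Hence $\Delta(x,x')=0$ for $x\ne x'$. On the diagonal, $|\Delta(x,x)|\ge m_0$. So the $X\times X$ matrix $\Delta$ satisfies
\begin{equation}\label{eq:diag}
\|\Delta\|_p^p\ge|X|\,m_0^p .
\end{equation}

Each $\Delta_x$ is a continuous polynomial on the $n$-fold product of the complex space of trace class operators. Consider its part that is homogeneous of degree $k_i$ in $R_i$ for each $i$. By Cauchy's inequality and (iii), this part is bounded by $m_1\prod_i\delta_0^{-k_i}$ on the product of the unit balls. Polarization in degree $k$ costs a factor $k^k/k!\le e^k$. So this part comes from a multilinear form of norm at most $m_1\prod_i(e/\delta_0)^{k_i}$.

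Insert the series $R_i=\sum_\alpha\varphi_\alpha(f^i_\om x')C_\alpha(f^i_\om x)$ in each argument of these forms. We obtain an absolutely convergent expansion
\[
\Delta(x,x')=\sum_\gamma a_\gamma(x)\,b_\gamma(x'),
\]
in which each $b_\gamma$ is a product of functions $\varphi_\alpha\circ f^i_\om$. Thus $|b_\gamma|\le1$ and
\[
\sum_\gamma\sup_X|a_\gamma|^p\le m_1^p\Big(\sum_{k\ge0}\big((e/\delta_0)^p\delta\big)^k\Big)^n\le m_1^pe^{\eta n}.
\]
The matrix $(a_\gamma(x)b_\gamma(x'))$ has rank at most one and norm at most $|X|\sup|a_\gamma|$. For $0<p\le1$, all matrices satisfy $\|A+A'\|_p^p\le\|A\|_p^p+\|A'\|_p^p$; see \cite{McCarthy}. Therefore $\|\Delta\|_p^p\le|X|^pm_1^pe^{\eta n}$. Comparison with \eqref{eq:diag} proves the lemma.
\end{proof}

\begin{proof}[Proof of the formula in Theorem \ref{ThmB}]
By Theorem \ref{ThmA}, it remains to show that $h(\mu|\bP)\ge\int\chi\,d\mu$. Fix a small $\eta>0$. The constants $C$ in this proof do not depend on $\eta$, and $n$ is taken large in terms of $\eta$.

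Take $G$ and $M_0$ from Lemma \ref{Lem:stable}. Enlarge $M_0$ so that $\chi$, $\|x\|$ and $d\mu/d(\bP\otimes\rho)$ are all at most $M_0$ outside a set of measure $\eta$. Put $\delta_0=\eta/M_0$, and choose $\delta$ and $\cP$ as in Lemma \ref{Lem:Bezout}. We discard the points whose forward orbit meets the exceptional null sets in (H1), (H2) or (H4).

Let $G_n$ be the set of $z\in G$ such that the conclusions of Lemma \ref{Lem:stable} and Proposition \ref{Prop:minor} hold at time $n$, and such that $\chi(z)$, $\|f^n_\om(x)\|$ and the density at $z$ are at most $M_0$. Then $\liminf\mu(G_n)\ge1-3\eta$.

Split $G_n$ according to the number $c\in\eta\Z$ with $c\le\chi<c+\eta$ and the first pair $(I,J)$, in some fixed enumeration, that satisfies Proposition \ref{Prop:minor}. By \eqref{eq:count} there are at most $e^{C\eta n}$ pieces $G_n(c,I,J)$. We claim that for almost every $\om$ and every atom $P$ of $\cP^n$, the $\om$-section $Z$ of $P\cap G_n(c,I,J)$ satisfies
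\begin{equation}\label{eq:atom}
\mu_\om(Z)\le e^{-n(c-C\eta)} .
\end{equation}

If $I=J=\emptyset$, then $c\le C_0\eta$ and there is nothing to prove. Otherwise fix the coordinates outside $J$, and let $Z'\subset\R^J$ be the corresponding slice of $Z$. Let $\Psi$ send a point of this slice of $\cB$ to the $I$-coordinates of its image under $f^n_\om$. The map $\Psi$ is $C^1$ on a neighbourhood of $Z'$, and we have the following three estimates.
\begin{itemize}
\item Its Jacobian on $Z'$ is at least $m_0=e^{n(c-C_0\eta)}$.
\item It is at most $e^{C\eta n}$-to-one on $Z'$. Indeed, by \eqref{eq:stable}, Lemma \ref{Lem:Bezout} applies to each finite subset of a fibre, with $m_1=e^{n(c+3\eta)}$.
\item The set $\Psi(Z')$ lies in a box of volume $\prod_{j\in I}(2M_0w_j^C)\le e^{C\eta n}$. Here we use $\cE(I)\le C_0\eta n$ and $|I|=o(n)$.
\end{itemize}
By the area formula, $Z'$ has Lebesgue measure at most $e^{-n(c-C\eta)}$. By (H5), the conditional measure of $\rho$ on the slice has density at most $e^{C\cE(J)}\le e^{C\eta n}$. Integrating over the slices and using $\mu_\om(Z)\le M_0\rho(Z)$ gives \eqref{eq:atom}.

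Let $\mathcal G_n$ be the partition formed by the pieces of $G_n$ and the complement of $G_n$. By \eqref{eq:atom},
\[
H(\cP^n|\om)\ge H(\cP^n\vee\mathcal G_n|\om)-\log\#\mathcal G_n\ge n\int_{G_n}\chi\,d\mu-C\eta n .
\]
It follows that
\[
h(\mu|\bP)\ge\int\chi\,d\mu-\sup_{\mu(E)\le4\eta}\int_E\chi\,d\mu-C\eta .
\]
Since $\chi$ is integrable, we may let $\eta\to0$.
\end{proof}

\section{The nonlinear wave equation}\label{S5}

\subsection{The setting and conditions (H1), (H3), (H5)}
Let $\D=(1-\partial_y^2)^{1/2}$, with symbol $\jp k=(1+k^2)^{1/2}$. In the variable $\psi=u+i\D^{-1}u_t$, equation \eqref{eq:NLW} reads
\begin{equation}\label{eq:half}
\psi_t=-i\D\psi-i\D^{-1}F'(\re\psi).
\end{equation}
We take $\cH=H^{1/2}(\T;\mathbb C)$ and $\cB=L^q(\T;\mathbb C)$ with $q=2d$, both as real spaces. The norm of $\psi$ in $\cH$ is the norm of $(u,u_t)$ in $H^{1/2}\times H^{-1/2}$.

Let $\cH_l$ be spanned by the Fourier modes with $2^{l-1}\le|k|+1<2^l$. Then $W$ is comparable to $\D$, and $\cH^{1/2}=H^1$. The basis $(e_j)$ consists of the normalized functions $e^{iky}$ and $ie^{iky}$. The map $f$ is defined at every point of $\cB$ whose solution exists up to time one, and we set $f=0$ elsewhere. We fix
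\[
s=\tfrac14,\qquad\eps=\tfrac1{16d},\qquad S=e^{-i\D}.
\]
Note that $8\eps<s$ and $H^{1/2-2\eps}\subset L^q$.

The group $e^{-it\D}$ is bounded on $L^q$, locally uniformly in $t$. Indeed, the multiplier $e^{-it|k|}$ is a combination of translations and Riesz projections, and $e^{-it\jp k}-e^{-it|k|}$ is square summable. The projections $P_N$ are also uniformly bounded on $L^q$.

Under $\rho$ the coordinates are independent Gaussian variables, with variance $(\beta\jp k)^{-1}$ at frequency $k$. The density $d\mu/d\rho$ is bounded. This gives (H5). The Gaussian fields $\psi-P_N\psi$ and $\xi$ have pointwise variances $O(N^{-1})$ and $O(\log N)$. Hence (H3) holds with $a=1/2$ and any $b\in(0,1/4)$.

Write $u=u_x(t,y)$ for the solution with initial datum $x$, and put $V=F''(u)$. Let $A(t,t')$, $0\le t'\le t\le1$, be the propagator of the linearized equation
\begin{equation}\label{eq:lin}
\phi_t=-i\D\phi-i\D^{-1}(V\re\phi).
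\end{equation}

\begin{lemma}\label{Lem:tame}
The norm of $u$ in $C^s([0,1]\times\T)$ is tame. So is the supremum over $t,t'$ of the norms of $A(t,t')$ on $L^q$, $H^{1/2-2\eps}$ and $H^{1/2}$. Condition (H1) holds.
\end{lemma}

\begin{proof}
Write the solution after time $t'$ as the free evolution of $\psi(t')$ plus a Duhamel term. Under $\rho$ the free evolution is a Gaussian field whose increments have variance $O(|t-t'|+|y-y'|)$. The Duhamel term is bounded in $L^\infty$ by $C\int_{t'}^t\|F'(u)\|_{L^2}$. Since $\mu$ is invariant and has bounded density, we get
\[
\int|u(t,y)-u(t',y')|^md\mu\le C_m(|t-t'|+|y-y'|)^{m/2}.
\]
Kolmogorov's continuity theorem gives the first assertion.

Let $r=d/(d-2)$. Then $1/r+1/q<1$. The kernel of $\D^{-1}$ has a logarithmic singularity, so $\D^{-1}$ maps $L^1$ to $L^q$. By Gronwall's inequality,
\[
\|A(t,t')\|_{L^q\to L^q}\le C\exp\Big(C\int_0^1\|V(t'')\|_{L^r}dt''\Big),\qquad\|V\|_{L^r}\le C(1+\|u\|_{L^d}^{d-2}).
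\]
By Jensen's inequality and invariance, each moment of the exponential is bounded by an integral $\int\exp(C'\|u\|_{L^d}^{d-2}+C')\,d\mu$. This is finite, because $d\mu/d\rho\le C\exp(-c\|u\|_{L^d}^d)$.

Duhamel's formula now shows that $A(t,t')-e^{-i(t-t')\D}$ maps $L^q$ to $H^1$ with tame norm. This gives the bounds on the two Sobolev spaces.

For (H1), write the solution with datum $x+\phi_0$ as $\psi+\phi$. Then
\[
\phi(t)=A(t,0)\phi_0-i\int_0^tA(t,t')\D^{-1}\big[F'(u+\re\phi)-F'(u)-V\re\phi\big](t')\,dt' .
\]
The bracket is a polynomial map from $L^q$ to $L^2$ with tame coefficients and with no constant or linear term. By the contraction principle, $\phi_0\mapsto\phi\in C([0,1];L^q)$ is defined and smooth on a ball whose radius has tame inverse, with tame bounds on its first two derivatives. Finally,
\[
(f-S)(x+\phi_0)=-i\int_0^1e^{-i(1-t)\D}\D^{-1}F'(u+\re\phi)\,dt ,
\]
and $\D^{-1}F'(\cdot)$ is a polynomial map from $L^q$ to $H^1$. This proves (H1).
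\end{proof}

\subsection{The derivative is almost orthogonal}

\begin{lemma}\label{Lem:H2}
Condition (H2) holds.
\end{lemma}

\begin{proof}
Call an operator \emph{admissible} if it is Hilbert--Schmidt from $H^{1/2-2\eps}$ to $H^{1+2\eps}$ with tame norm. This is the property required of $K$.

Put $\hat A(t)=e^{it\D}A(t,0)$ and $G(t)\phi=-ie^{it\D}\D^{-1}(V(t)\re e^{-it\D}\phi)$. Then
\[
\hat A(1)=1+\int_0^1G(t)\,dt+\int_0^1\!\!\int_0^tG(t)G(t')\hat A(t')\,dt'dt .
\]
The last term is admissible, since its integrand factors as
\[
H^{1/2-2\eps}\xrightarrow{\ G(t')\hat A(t')\ }H^1\hookrightarrow H^{2\eps}\xrightarrow{\ G(t)\ }H^{1+2\eps}.
\]
The outer maps have tame norms, because multiplication by $V\in C^s$ is bounded on $L^2$ and on $H^{2\eps}$. The inclusion is Hilbert--Schmidt.

Write $\int_0^1G\,dt=G_++G_-$, where $G_+$ is complex linear and $G_-$ is antilinear. Their Fourier matrices are $-\frac i2\jp j^{-1}m^\pm_{jk}$, with
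\[
m^\pm_{jk}=\int_0^1e^{it(\jp j\mp\jp k)}\,\hat V(t,j\mp k)\,dt .
\]
The squared Hilbert--Schmidt norm of the part of $G_\pm$ given by a set of entries is comparable to the sum over that set of
\begin{equation}\label{eq:HS}
|m^\pm_{jk}|^2\jp j^{4\eps}\jp k^{4\eps-1}.
\end{equation}

Consider first the entries with $j$ and $k$ in different blocks $\cH_l$. Fix $m=j\mp k$. Then $|k|+1$ lies within $|m|$ of a power of two. So the sum of the weights $\jp j^{4\eps}\jp k^{4\eps-1}$ over these $k$ is at most
\[
C\jp m^{4\eps}\sum_{|k|\le4|m|}\jp k^{4\eps-1}+C\sum_{2^l\ge|m|}|m|\,2^{l(8\eps-1)}\le C\jp m^{8\eps}.
\]
These entries contribute at most $C\sup_t\|V(t)\|^2_{H^{4\eps}}\le C\|V\|_{C^s}^2$.

Consider next the entries of $G_-$ with $j$ and $k$ in the same block $\cH_l$. Divide $[0,1]$ into about $2^{l/2}$ equal intervals, and freeze $V$ on each of them. This changes $V$ by at most $C2^{-ls/2}\|V\|_{C^s}$. The integral of $e^{it(\jp j+\jp k)}$ over each interval is $O(2^{-l})$. By Minkowski's inequality and Parseval's identity, for each $k$,
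\[
\sum_j|m^-_{jk}|^2\le C\big(2^{-ls/2}+2^{-l/2}\big)^2\|V\|_{C^s}^2 .
\]
By \eqref{eq:HS}, these entries contribute at most $C\|V\|_{C^s}^2\sum_l2^{l(8\eps-s)}$, and the series converges.

What remains is the block diagonal part $D$ of $G_+$. Since $V$ is real, $\D^{-1}V$ is self-adjoint on $H^{1/2}$. Hence $D$ is skew-adjoint, and its norm on $\cH_l$ is at most $C2^{-l}\|V\|_{L^\infty}$. So $e^D$ is orthogonal and preserves each $\cH_l$, and $e^D-1-D$ has norm at most $C4^{-l}\|V\|^2_{L^\infty}$ on $\cH_l$. Its Hilbert--Schmidt norm on $\cH_l$, from $H^{1/2-2\eps}$ to $H^{1+2\eps}$, is at most $C2^{l(4\eps-1)}\|V\|_{L^\infty}^2$. It is therefore admissible, and (H2) holds with $U=Se^D$.
\end{proof}

\subsection{Secant operators}
The obvious secant operator is obtained by changing $V$ in \eqref{eq:lin}. It does not satisfy (H4), since $\D^{-1}$ just fails to be of trace class. We instead decompose the quadratic term in the manner of Bony's paraproduct \cite{Bony}, and let the operator act on the factor of lower frequency.

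\begin{lemma}\label{Lem:H4}
Condition (H4) holds.
\end{lemma}

\begin{proof}
\emph{Step 1: the partition.} Let $\nu(x)\ge1$ be an integer valued tame bound for the quantities in Lemma \ref{Lem:tame}. Put $\sigma=s/2$ and $\delta_\nu=\delta'\nu^{-d-2}$, where $\delta'\in(0,1)$ will be small.

The ball of radius $\nu$ in $C^s([0,1]\times\T)$ is covered by $\exp((C\nu/\gamma)^C)$ uniform balls of radius $\gamma$. By interpolation, it is covered by $\exp((C\nu/\delta_\nu)^{C})$ sets of $C^\sigma$-diameter at most $\delta_\nu$. We partition the initial data first by the value of $\nu$, and then by the set of this cover that contains $u_x$. Since $\nu$ is tame, this partition has finite entropy. Fix an atom $P$.

\emph{Step 2: an algebra of kernels.} Choose $x^\circ\in P$, and put $v_{x'}=u_{x'}-u_{x^\circ}$ for $x'\in P$. For $l\ge1$ let $\mathbb G_l$ be the grid obtained by dividing each factor of $[0,1]\times\T$ into $2^l$ equal parts. The \emph{generators of level $l$} are the functions
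\[
x'\mapsto\frac{v_{x'}(\mathsf p)-v_{x'}(\mathsf p')}{\delta_\nu|\mathsf p-\mathsf p'|^\sigma},\qquad\mathsf p,\mathsf p'\in\mathbb G_l,\quad0<|\mathsf p-\mathsf p'|\le20\cdot2^{-l}.
\]
At level one we add the function $x'\mapsto v_{x'}(0,0)/\delta_\nu$. All generators are bounded by one, and there are at most $C4^l$ of level $l$.

For a finite, possibly empty, word $\alpha$ in the generators, let $\varphi_\alpha$ be the product of its letters and $|\alpha|$ the sum of their levels. There are at most $C^m$ words with $|\alpha|=m$. For a Banach space $E$, let $\cW(E)$ be the Banach space of functions $P\times P\to E$ of the form $\sum_\alpha\varphi_\alpha(x')C_\alpha(x)$, with the norm
\[
\inf\sum_\alpha2^{\sigma|\alpha|/2}\sup_{x\in P}\|C_\alpha(x)\|_E .
\]
The infimum is taken over all such representations. Then $\cW(\R)$ is a Banach algebra, and bounded bilinear maps extend to these spaces with the same norm. Bounded functions of $x$ alone belong to them, with norm at most their supremum.

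By H\"older's inequality and the bound on the number of words, there is an absolute constant $p<1$ such that
\begin{equation}\label{eq:Holder}
\sum_\alpha c_\alpha^p\le C\Big(\sum_\alpha2^{\sigma|\alpha|/2}c_\alpha\Big)^p\qquad\text{for all }c_\alpha\ge0 .
\end{equation}

Let $w=u_x-u_{x'}=v_x-v_{x'}$. We claim that $w$ is a H\"older function on $[0,1]\times\T$ with values in $\cW(\R)$, and that
\begin{equation}\label{eq:w}
\|w\|_{C^{\sigma/2}(\cW(\R))}\le C\delta_\nu .
\end{equation}
For $v_x$ this is clear. For $v_{x'}$, let $\mathsf p_l\in\mathbb G_l$ be a grid point nearest to $\mathsf p$. The increment $v_{x'}(\mathsf p_l)-v_{x'}(\mathsf p_{l-1})$ is a multiple of a generator of level $l$, with coefficient at most $C\delta_\nu2^{-l\sigma}$. Its norm is thus at most $C\delta_\nu2^{-l\sigma/2}$. The same bound holds for $v_{x'}(\mathsf p_l)-v_{x'}(\mathsf p'_l)$ if $|\mathsf p-\mathsf p'|\le2^{-l}$. Summing over the levels proves \eqref{eq:w}.

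\emph{Step 3: the perturbation of the generator.} Write
\[
F'(u_x)-F'(u_{x'})=Vw+\Xi\,w^2,\qquad V=F''(u_x),
\]
where $\Xi$ is a polynomial in $u_x$ and $w$. By \eqref{eq:w}, $\|\Xi\|_{C^{\sigma/2}(\cW(\R))}\le C\nu^d$.

Let $\vartheta$ be a smooth even real function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $l\ge0$ let $S_l$ be the Fourier multiplier $\vartheta(2^{-l}k)$ in the variable $y$, and put $S_{-1}=0$. Telescoping the squares $(S_lw)^2$ gives the uniformly convergent series
\[
\Xi\,w^2=\sum_{l,m\ge0}\Xi_{l,m}\cdot(S_l+S_{l-1})w,\qquad \Xi_{l,m}=(S_m-S_{m-1})\big[\Xi\cdot(S_l-S_{l-1})w\big].
\]
The usual Littlewood--Paley estimates for H\"older functions hold for functions with values in any Banach space. They bound $(S_l-S_{l-1})w$ by $C\delta_\nu2^{-l\sigma/4}$ in $C^{\sigma/4}(\cW(\R))$, and then give
\[
\|\Xi_{l,m}(t,y)\|_{\cW(\R)}\le C\nu^d\delta_\nu2^{-(l+m)\sigma/4}.
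\]

Define an operator on $\cH$ by
\[
M(t)\phi=-i\sum_{l,m\ge0}\D^{-1}\big[\Xi_{l,m}(t)\cdot(S_l+S_{l-1})\re\phi\big].
\]
The bracket has frequencies $|k|\le2^{l+m+2}$. Let $\mathsf d_y$ be the Dirac mass at $y$ truncated to these frequencies. The term with indices $(l,m)$ is then the integral over $y\in\T$ of $\Xi_{l,m}(t,y)$ times the rank one operator
\[
\phi\longmapsto-i\,\big((S_l+S_{l-1})\re\phi\big)(y)\;\D^{-1}\mathsf d_y .
\]
This operator does not depend on $x$ or $x'$. Since $\sum_{|k|\le2^n}\jp k^{-1}\le C(n+1)$, its norm on $H^{1/2}$ is at most $C(l+m+1)$. Let $\mathfrak S_1$ denote the trace class of $\cH$. Summing over $l$ and $m$, we see that $t\mapsto M(t)$ is continuous with values in $\cW(\mathfrak S_1)$, with norm at most $C\nu^d\delta_\nu$. It vanishes for $x'=x$.

\emph{Step 4: the secant operator.} Suppose that $x-x'\in\cH$. The difference $\phi$ of the two solutions of \eqref{eq:half} belongs to $C([0,1];\cH)$, and $\re\phi=w$. By Step 3, it solves \eqref{eq:lin} with the additional term $M(t)\phi$ on the right. Therefore $f(x)-f(x')=(Df(x)+R(x,x'))(x-x')$, where $R$ is the Dyson series
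\[
R=\sum_{n\ge1}\ \int_{0<t_1<\dots<t_n<1}A(1,t_n)M(t_n)A(t_n,t_{n-1})\cdots M(t_1)A(t_1,0)\,dt_1\cdots dt_n .
\]

The propagators depend on $x$ alone and have norm at most $\nu$. The integrands are continuous with values in $\cW(\mathfrak S_1)$. Indeed, $e^{it\D}A(t,t')e^{-it'\D}$ is Lipschitz in operator norm, uniformly on $P$, and the free group acts continuously in trace norm on each rank one operator of Step 3. It follows that
\[
\|R\|_{\cW(\mathfrak S_1)}\le\nu\big(e^{C\nu^{d+1}\delta_\nu}-1\big)\le C\delta' ,
\]
and that $R(x,x)=0$. By \eqref{eq:Holder}, (H4) holds once $\delta'$ is small enough.
\end{proof}

\subsection{Proof of Theorem \ref{ThmC}}
We have verified (H1)--(H5). So the formula and its finiteness follow from Theorems \ref{ThmA} and \ref{ThmB}, and the bound on the exponents follows from \eqref{eq:exps}.

For the last assertion, let $f_N$ be the time-one map of
\[
\psi_t=-i\D\psi-i\D^{-1}P_NF'(P_N\re\psi).
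\]
This flow is the product of the Galerkin system with an orthogonal flow on the remaining modes. It preserves the measure $d\mu_N=Z_N^{-1}\exp(-\beta\int F(P_Nu)\,dy)\,d\rho$. By subadditivity,
\begin{equation}\label{eq:Gal}
h_N\le\frac1T\int\vol(Df_N^T)\,d\mu_N\qquad\text{for every }T\ge1 .
\end{equation}

Fix $T$. The proofs of Lemmas \ref{Lem:tame} and \ref{Lem:H2} apply to $(f_N,\mu_N)$ with moment bounds that are uniform in $N$; multiplication by $V$ is replaced by $P_NF''(P_Nu)P_N$. Write $A_N=Df_N^T=U+K$. Then $A_NA_N^*-1=KU^*+UK^*+KK^*$. So \eqref{eq:block} and Lemma \ref{Lem:vol} give
\begin{equation}\label{eq:Galtail}
\int\big|\vol(A_N)-\tfrac12\vol(P_MA_NA_N^*P_M)\big|\,d\mu_N\le C_TM^{-2\eps}
\end{equation}
for all $N$ and $M$. The same bound holds for $Df^T$ and $\mu$.

The densities $d\mu_N/d\rho$ converge boundedly to $d\mu/d\rho>0$. Since $P_N\to1$ strongly on $L^q$, Gronwall's inequality shows that for almost every datum the truncated solutions converge to the true one in $C([0,T];L^q)$. The potentials then converge in $C([0,T];L^2)$.

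Now $\D^{-1}V$ is compact on $\cH$, with norm at most $C\|V\|_{L^2}$. Hence $A_N\to Df^T$ in operator norm, almost everywhere. Together with \eqref{eq:Galtail} and the uniform moment bounds, this gives $\int\vol(Df_N^T)\,d\mu_N\to\int\vol(Df^T)\,d\mu$. Let $N\to\infty$ and then $T\to\infty$ in \eqref{eq:Gal}. \qed

\section{Entropy without positive exponents}\label{S6}

We construct the example announced in Theorem \ref{ThmB}. In it, the expansion is shared among more and more directions as time goes on.

Katok \cite{Katok} constructed an area preserving $C^\infty$ diffeomorphism of the disc that has a positive exponent almost everywhere and is infinitely tangent to the identity on the boundary. Extend it by the identity and make a radial change of variables. We obtain a $C^\infty$ diffeomorphism $\mathsf g$ of $\R^2$ that equals the identity outside a disc, preserves the standard Gaussian measure $\gamma$, and satisfies
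\[
\lambda:=\inf_{n\ge1}\frac1n\int\log\|D\mathsf g^n\|\,d\gamma>0 .
\]

Let $\cH$ be the space of square summable sequences $(x^0,x^1,\dots)$ in $\R^2$. We put site $0$ in $\cH_1$, and the sites $2^{l-2}\le j<2^{l-1}$ in $\cH_l$ for $l\ge2$. Let $\cB$ be the completion of $\cH$ in the norm $|W^{-1}\cdot|$, and let $\rho=\gamma\otimes\gamma\otimes\cdots$.

Let $\om=(\om_i)_{i\in\Z}$ be independent positive integers with $\bP(\om_i=j)=2^{-j}$, and let $\theta$ be the shift. The map $f_\om$ applies $\mathsf g$ to $x^0$, and then exchanges the contents of the sites $0$ and $\om_0$. The measure $\mu=\bP\otimes\rho$ is invariant.

\emph{The hypotheses hold.} Conditions (H1) and (H2) hold with $S=U=1$ and with $L$ a polynomial in $\om_0$. Condition (H3) holds with $a=1/2$ and $b=0$, and (H5) is clear.

For (H4), partition according to $x^0$, using finitely many small squares that cover the closed disc, and their complement. On the complement take $R=0$. On a square, $R$ is the exchange composed with the $2\times2$ matrix
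\[
\int_0^1D\mathsf g\big(x^0+t(x'^0-x^0)\big)\,dt-D\mathsf g(x^0).
\]
Rescale the variable $x'^0$ so that the square has unit size. Every $C^r$ norm of this matrix, as a function of $x'^0$ on the doubled square, then tends to zero with the size of the square, uniformly in $x^0$. Multiplying by a cutoff and expanding in a real Fourier series in $x'^0$ gives (H4) with $p=1/2$.

\emph{The entropy is positive.} Regard the contents of the sites as particles. Let $n_j=n_j(\om)$ be the number of times before time $n$ at which $\mathsf g$ is applied to the particle that starts at site $j$. Then $\sum_jn_j=n$, and $Df^n_\om(x)$ is a permutation of the sites composed with $\bigoplus_jD\mathsf g^{n_j}(x^j)$. Hence
\[
\int\vol(Df^n_\om(x))\,d\rho\ge\sum_j\int\log\|D\mathsf g^{n_j}\|\,d\gamma\ge n\lambda .
\]
By the formula in Theorem \ref{ThmB}, $h(\mu|\bP)\ge\lambda>0$.

\emph{The exponents vanish.} Follow the particle that is at site $0$ at a given time. It moves to site $j$ with probability $2^{-j}$, and stays there for a mean time $2^j$. So its successive return times to site $0$ are independent and identically distributed, with infinite mean.

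By Chernoff's bound for truncated return times, for every $\eta>0$ the probability of $\eta n$ returns within time $n$ is exponentially small in $n$. At most $n$ particles visit site $0$ before time $n$. The Borel--Cantelli lemma gives $\max_jn_j=o(n)$ almost surely. Therefore $\log\|Df^n_\om(x)\|$ and $\log\|Df^n_\om(x)^{-1}\|$ are both $o(n)$, and all Lyapunov exponents are zero. This completes the proof of Theorem \ref{ThmB}. \qed

\begin{thebibliography}{99}

\bibitem{BL} J. Bahnm\"uller and P.-D. Liu, Characterization of measures satisfying the Pesin entropy formula for random dynamical systems, \emph{J. Dynam. Differential Equations} \textbf{10} (1998), 425--448.

\bibitem{BCRS} E. Becker, J.-P. Cardinal, M.-F. Roy and Z. Szafraniec, Multivariate Bezoutians, Kronecker symbol and Eisenbud--Levine formula, in \emph{Algorithms in Algebraic Geometry and Applications}, Progr. Math. \textbf{143}, Birkh\"auser, 1996, 79--104.

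\bibitem{Biskamp} M. Biskamp, Pesin's formula for random dynamical systems on $\R^d$, arXiv:1201.1191.

\bibitem{BY} A. Blumenthal and L.-S. Young, Entropy, volume growth and SRB measures for Banach space mappings, \emph{Invent. Math.} \textbf{207} (2017), 833--893.

\bibitem{Bony} J.-M. Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{14} (1981), 209--246.

\bibitem{Burguet} D. Burguet, Entropy of physical measures for $C^\infty$ smooth systems, arXiv:1812.04308.

\bibitem{Friedlander} L. Friedlander, An invariant measure for the equation $u_{tt}-u_{xx}+u^3=0$, \emph{Comm. Math. Phys.} \textbf{98} (1985), 1--16.

\bibitem{Gray} R. M. Gray, \emph{Entropy and Information Theory}, 2nd ed., Springer, 2011.

\bibitem{Katok} A. Katok, Bernoulli diffeomorphisms on surfaces, \emph{Ann. of Math.} \textbf{110} (1979), 529--547.

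\bibitem{Kozlovski} O. S. Kozlovski, An integral formula for topological entropy of $C^\infty$ maps, \emph{Ergodic Theory Dynam. Systems} \textbf{18} (1998), 405--424.

\bibitem{LY85} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms. I, \emph{Ann. of Math.} \textbf{122} (1985), 509--539.

\bibitem{LY88} F. Ledrappier and L.-S. Young, Entropy formula for random transformations, \emph{Probab. Theory Related Fields} \textbf{80} (1988), 217--240.

\bibitem{LS13} Z. Li and L. Shu, The metric entropy of random dynamical systems in a Hilbert space: characterization of invariant measures satisfying Pesin's entropy formula, \emph{Discrete Contin. Dyn. Syst.} \textbf{33} (2013), 4123--4155.

\bibitem{LS14} Z. Li and L. Shu, The metric entropy of random dynamical systems in a Banach space: Ruelle inequality, \emph{Ergodic Theory Dynam. Systems} \textbf{34} (2014), 594--615.

\bibitem{LL} Z. Lian and K. Lu, Lyapunov exponents and invariant manifolds for random dynamical systems in a Banach space, \emph{Mem. Amer. Math. Soc.} \textbf{206} (2010), no.~967.

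\bibitem{LZ} C. Luo and Y. Zhao, Characterization of SRB measures for random dynamical systems in a Banach space, arXiv:2210.08967.

\bibitem{Mane} R. Ma\~n\'e, A proof of Pesin's formula, \emph{Ergodic Theory Dynam. Systems} \textbf{1} (1981), 95--102.

\bibitem{McCarthy} C. A. McCarthy, $c_p$, \emph{Israel J. Math.} \textbf{5} (1967), 249--271.

\bibitem{MV} H. P. McKean and K. L. Vaninsky, Statistical mechanics of nonlinear wave equations, in \emph{Trends and Perspectives in Applied Mathematics}, Appl. Math. Sci. \textbf{100}, Springer, 1994, 239--264.

\bibitem{Pesin} Ya. B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} \textbf{32}(4) (1977), 55--114.

\bibitem{Ruelle78} D. Ruelle, An inequality for the entropy of differentiable maps, \emph{Bol. Soc. Brasil. Mat.} \textbf{9} (1978), 83--87.

\bibitem{Ruelle82} D. Ruelle, Characteristic exponents and invariant manifolds in Hilbert space, \emph{Ann. of Math.} \textbf{115} (1982), 243--290.

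\bibitem{TSM} S. Tatikonda, A. Sahai and S. Mitter, Stochastic linear control over a communication channel, \emph{IEEE Trans. Automat. Control} \textbf{49} (2004), 1549--1561.

\bibitem{Thieullen} P. Thieullen, Fibr\'es dynamiques asymptotiquement compacts. Exposants de Lyapounov. Entropie. Dimension, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{4} (1987), 49--97.

\bibitem{Zhidkov} P. E. Zhidkov, An invariant measure for a nonlinear wave equation, \emph{Nonlinear Anal.} \textbf{22} (1994), 319--325.

\end{thebibliography}

\end{document}
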